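# $n$-representation-finite algebras of all higher Dynkin types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iyama and Oppermann proved that the cuts of their type $A$ quivers give $n$-representation-finite algebras, all related by $n$-APR tilting. We prove this, for every $n$, for the quivers attached to all module categories over the fusion categories of $SU(n+1)$. We also show that the tilting class is determined by the ungraded preprojective algebra, and we extend Gabriel's finiteness criterion to this setting.

## 1. Introduction

Fix $n\ge1$ and put $N=n+1$. A finite-dimensional algebra $\Lambda$ is *$n$-representation-finite* ($n$-RF) if $\operatorname{gl.dim}\Lambda\le n$ and it has an $n$-cluster tilting module. Its preprojective algebra is $\widehat\Lambda=T_\Lambda\operatorname{Ext}^n_\Lambda(D\Lambda,\Lambda)$.

### Known results

A *cut* of a quiver $Q$ is a set $C$ of arrows such that every closed path of length $N$ passes through $C$ exactly once. Write $Q_C$ for $Q$ with $C$ removed. Iyama and Oppermann [IO1, Theorem 5.6] proved that, for their type $A$ algebras $\widehat\Lambda^{(n,s)}$, all quotients $\widehat\Lambda^{(n,s)}/(C)$ are $n$-RF and are iterated $n$-APR tilts of one another.

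For $n=1$ the same statement holds classically in all types $ADE$. For $n=2$, Herschend and Iyama [HI1] showed that cuts of selfinjective quivers with potential give $2$-RF algebras. They proved transitivity of tilting under additional hypotheses. Evans and Pugh [EP] studied selfinjective algebras attached to the $SU(3)$ analogues of Dynkin diagrams (see also [Co]), and Haden [Ha] treated cuts in type $D$, again for $n=2$.

For general $n$, Grant and Iyama [GI] described $\widehat\Lambda$ for Koszul $n$-RF algebras. Dramburg and Sandøy [DS] showed that its preprojective gradings come, up to automorphism, from gradings of the arrows. These two results presuppose $n$-representation-finiteness and do not give transitivity.

### Hecke quivers

Let $k$ be a field and $Q$ a finite connected quiver. Put $S=k^{Q_0}$ and $\otimes=\otimes_S$. Let $V$ be the $S$-bimodule spanned by the arrows, and $V^m=V^{\otimes m}$. Paths compose from left to right.

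For $q\in k^\times$ put $[m]=q^{m-1}+q^{m-3}+\dots+q^{1-m}$ and $[-m]=-[m]$. Then
$$[j][i+1]-[i][j-1]=[i+j].\tag{1}$$
Let $h$ be the least positive integer with $[h]=0$, or $h=\infty$ if there is none. Assume $h>N$.

Let $U$ be a bimodule endomorphism of $V^2$, and write $U_i$ for its action on the factors $i,i+1$. Suppose

**(H1)** $U^2=[2]U$ and $U_1U_2U_1-U_1=U_2U_1U_2-U_2$.

Then the Hecke algebra acts on $V^m$. For $m<h$ it contains the antisymmetrising and symmetrising idempotents $\alpha_m,\sigma_m$, with
$$K_m:=\operatorname{im}\alpha_m=\bigcap_i\operatorname{im}U_i,\qquad \ker\sigma_m=\sum_i\operatorname{im}U_i.$$
Here $K_0=S$ and $K_1=V$. The idempotents satisfy the standard recursions [We]
$$[m+1]\alpha_{m+1}=\alpha_m\big([m]U_m-[m-1]\big)\alpha_m,\qquad [m+1]\sigma_{m+1}=\sigma_m\big([m+1]-[m]U_m\big)\sigma_m,\tag{2}$$
where $\alpha_m,\sigma_m$ act on the first $m$ factors. The mirror images of (2), using the last $m$ factors and $U_1$, also hold.

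**Definition.** $(Q,U)$ is a *Hecke quiver of rank $N$* if (H1) and the following hold.

**(H2)** The antisymmetriser on $N+1$ factors vanishes: $[N]\alpha_NU_N\alpha_N=[n]\alpha_N$, together with its mirror image.

**(H3)** $K_N$ has a basis $(\omega_x)_{x\in Q_0}$ with $\omega_x\in e_xV^Ne_x$, such that the rotation $a_1\cdots a_N\mapsto a_2\cdots a_Na_1$ multiplies $\omega=\sum_x\omega_x$ by $(-1)^n$.

It is *Dynkin* if $h<\infty$ and $\sigma_{h-N+1}=0$. It is *unitary* if $k=\mathbb C$, the numbers $[1],\dots,[N]$ are positive reals, and $U$ is self-adjoint when paths are declared orthonormal. Put
$$\Pi=kQ/(K_2),\qquad \Lambda_C=\Pi/(C).$$

### New results

**Theorem A.** Let $(Q,U)$ be a Dynkin Hecke quiver of rank $n+1$ over any field.

1. $Q$ has a cut if and only if all its closed paths have length divisible by $n+1$.
2. For every cut $C$, the quiver $Q_C$ is acyclic, $\Lambda_C$ is $n$-RF, and $\widehat{\Lambda_C}\cong\Pi$.
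3. All the $\Lambda_C$ are iterated $n$-APR tilts of one another.

**Theorem B.** Let $(Q,U)$ be unitary, and let $\rho$ be the spectral radius of the adjacency matrix of $Q$. Then $(Q,U)$ is Dynkin if and only if $\rho<n+1$. If $C$ is a cut with $Q_C$ acyclic, then $\Lambda_C$ is $n$-RF when $\rho<n+1$, and $n$-representation-infinite otherwise.

**Theorem C.** Let $(Q,U)$ be unitary and Dynkin, with a cut $C$.

1. $\operatorname{Out}(\Lambda_C)$ is finite, $HH^1(\Lambda_C)=0$, and $\Lambda_C$ is fractionally Calabi–Yau.
2. Every $n$-RF algebra whose preprojective algebra is isomorphic to $\Pi$, as an ungraded algebra, is isomorphic to $\Lambda_{C'}$ for a cut $C'$.
3. Two such Hecke quivers of rank $n+1$ give the same $n$-APR tilting class if and only if, after relabelling vertices, a unitary bimodule isomorphism $V\to V'$ carries $U$ to $U'$.

Part 2 uses a result about arbitrary $n$-RF algebras. It gives an intrinsic form of [IO1, Theorem 4.23], where the admissible sets are by definition those reached by mutation.

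**Theorem D.** Let $\Lambda$ be a basic connected $n$-RF algebra over an algebraically closed field, with $HH^1(\Lambda)=0$. An $n$-RF algebra $\Lambda'$ is obtained from $\Lambda$ by iterated $n$-APR tilting complexes if and only if $\widehat{\Lambda'}\cong\widehat\Lambda$ as ungraded algebras.

Over $\mathbb C$, the type $A$ theorem of [IO1] is one case of Theorem A. For $n=1$, Theorem B is Gabriel's criterion. We do not claim that every $n$-RF algebra comes from a Hecke quiver.

### Facts used

Modules are left modules. Put $\nu_n=\nu[-n]$ and $\mathcal U=\operatorname{add}\{\nu_n^i\Lambda\mid i\in\mathbb Z\}\subset D^b(\Lambda)$.

**(F1)** If $\operatorname{gl.dim}\Lambda\le n$, then $\Lambda$ is $n$-RF if and only if $D\Lambda\in\mathcal U$. In that case $\mathcal U=\mathcal U[n]$ is $n$-cluster tilting and $\widehat\Lambda$ is finite-dimensional and selfinjective ([IO1, §2], [IO2, §3]). If instead all $\nu_n^{-r}\Lambda$, $r\ge0$, are modules, $\Lambda$ is called $n$-representation-infinite [HIO].

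**(F2)** Let $\Lambda$ be basic and $n$-RF. For integers $m_x$ put $T_m=\bigoplus_x\nu_n^{-m_x}\Lambda e_x$. Compatibly with composition,
$$\operatorname{Hom}(T_m,\nu_n^{-i}T_m)=\bigoplus_{x,y}e_x\widehat\Lambda_{\,i+m_y-m_x}e_y .$$
If $\Lambda e_x$ is simple and not injective, then $T_{\delta_x}$ is the $n$-APR tilting module at $x$. The iterated $n$-APR tilting complexes are exactly the $T_m$ that are convex in $\mathcal U$. They preserve $\widehat\Lambda$. See [IO1, §§2–4], especially Theorem 4.15.

## 2. Examples

Call $Q$ *coloured* if all its closed paths have length divisible by $N$. The data $U,\omega$ lift to the cover $Q\times\mathbb Z/N$, in which arrows raise the second coordinate by one. A connected component $Q^\sharp$ of this cover is coloured, and $Q^\sharp\cong Q$ if $Q$ is coloured.

Suppose (H3) holds with some eigenvalue $\zeta$ in place of $(-1)^n$. Then $\zeta^N=1$, and multiplying $\omega_{(x,c)}$ by $((-1)^n\zeta)^c$ gives (H3) on $Q^\sharp$.

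**Higher Dynkin diagrams.** Let $\mathcal C$ be the unitary fusion category of $SU(N)$ at level $\ell\ge1$, with vector object $X$. Put $h=N+\ell$ and $q=e^{\pi i/h}$. There is a self-adjoint $U\in\operatorname{End}(X^{\otimes2})$ satisfying (H1) and (H2). The space $\operatorname{Hom}(\mathbf 1,X^{\otimes N})$ is spanned by an isomorphism $\omega_0$ onto $\operatorname{im}\alpha_N$; see [We, CE].

Let $\mathcal M$ be any indecomposable finite semisimple $\mathcal C$-module category. It is unitarisable [CGGH] and has a module trace [Sch]. Take its simple objects as vertices, and orthonormal bases of $\operatorname{Hom}(x,X\otimes y)$ as arrows $x\to y$. Then
$$e_xV^me_y=\operatorname{Hom}(x,X^{\otimes m}\otimes y),$$
and $U$ acts by composition. The elements $\omega_x=\operatorname{tr}(1_x)\,\omega_0\otimes1_x$ form a basis of $K_N$. The coefficient of $a_1\cdots a_N$ in $\omega$ is
$$\operatorname{tr}\big(a_1^*(1\otimes a_2^*)\cdots(1\otimes a_N^*)(\omega_0\otimes1)\big).$$
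The trace is cyclic and compatible with partial traces, so rotating the path amounts to rotating $\omega_0$. This multiplies $\omega_0$ by a scalar.

Thus $Q^\sharp$ is a unitary Hecke quiver. It is Dynkin by §6, since $[2]<2$. **So Theorems A and C apply to every $\mathcal M$.** For $n=3$ this includes the three charge conjugation series and the six exceptional module categories constructed in [CE].

**Type $A$.** This corresponds to $\mathcal M=\mathcal C$ with $\ell=s-1$, and can be written down directly. A vertex $(\ell_1,\dots,\ell_N)$ of $Q^{(n,s)}$ is a configuration of $N$ cyclically numbered particles on $\mathbb Z/h$ with gaps $\ell_i+1$. An arrow moves one particle one step forward.

Suppose particle $i$ is $d$ steps ahead of particle $j$. On the paths "$i$ then $j$" and "$j$ then $i$", omitting one if it does not exist, put
$$U=\frac1{[d]}\begin{pmatrix}[d+1]&-\sqrt{[d+1][d-1]}\\-\sqrt{[d+1][d-1]}&[d-1]\end{pmatrix}.$$
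Put $U=0$ on paths moving one particle twice. Up to signs of basis paths, this is Wenzl's representation [We].

Rescale each arrow moving $i$ by $\prod_{j\ne i}[\operatorname{dist}(i,j)]^{1/2}$, computed at its source. The relations $\operatorname{im}U$ become exactly the commutativity and zero relations of $\widehat\Lambda^{(n,s)}$, and $\omega$ is the signed sum of the $N$-cycles.

**The case $n=1$.** Let $Q$ be the double of a connected acyclic quiver $\Delta$ with at least one arrow. Let $\varphi$ be its Perron–Frobenius vector, and put
$$[2]=\rho,\qquad \omega=\sum_{a:x\to y\text{ in }\Delta}\sqrt{\varphi_x\varphi_y}\,(aa^*-a^*a).$$
Let $U/[2]$ be the orthogonal projection onto the span of the $\omega_x$. This is the usual Temperley–Lieb action on paths, and the cut $\{a^*\}$ gives $\Lambda_C=\mathbb C\Delta$.

**Characteristic $p>N$.** In the first example replace both $\mathcal C$ and $\mathcal M$ by the symmetric fusion category $\mathrm{Ver}_p$. Take $X=L_N$, $q=1$, $U=1-\text{swap}$, and use dual bases in place of adjoints. Here $\bigwedge^NX=\mathbf 1$, the antisymmetriser on $N+1$ factors vanishes, and $S^{p-N+1}X=0$ [EOV]. So Theorem A applies to $Q^\sharp$, where $Q$ has vertices $1,\dots,p-1$ and an arrow $x\to y$ exactly when
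$$|x-y|<N<x+y<2p-N\quad\text{and}\quad x+y+N\text{ is odd}.$$

## 3. The Koszul complex

Let $(Q,U)$ be a Hecke quiver. The next two lemmas adapt Gurevich's arguments for Hecke symmetries on vector spaces [Gu].

**Lemma 1.** For $0\le j\le N$, the contraction $\iota:K_j^*\to K_{N-j}$, $\xi\mapsto(\xi\otimes1)\omega$, is bijective.

*Proof.* We have $\omega\in K_j\otimes K_{N-j}$. Let $W_j\subset K_j$ be the smallest sub-bimodule with $\omega\in W_j\otimes V^{N-j}$. Then $W_0=K_0$, $W_N=K_N$, and $W_{j+1}\subset W_j\otimes V$.

Let $0<j<N$, assume $W_{j+1}=K_{j+1}$, and put $p=\alpha_j\otimes\alpha_N$. By (H2), $[N]pU_jp=[n]p$. So (1) and (2) give
$$p(\alpha_{j+1}\otimes1)p=\frac{[N-j]}{[N][j+1]}\,p .$$
The scalar is nonzero, and the left side has image in $W_j\otimes K_N$. Since $K_N\cong S$, we get $W_j=K_j$.

By descending induction this holds for all $j$. The mirror argument treats the second factor. Hence the tensor $\omega\in K_j\otimes K_{N-j}$ is nondegenerate. ∎

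In particular every arrow lies on a closed path of length $N$, so $Q$ is strongly connected.

Let $\Pi^{(i)}$ be the part of $\Pi$ of path length $i$. The Koszul complex is $K_N\otimes\Pi\to\dots\to K_0\otimes\Pi$. Its differential $d_R$ moves the last factor of $K_j$ into $\Pi$.

**Lemma 2.** The Koszul complex is exact at $K_j\otimes\Pi^{(i)}$ whenever $0<i+j<h$.

*Proof.* This is clear if $i=0$ or $j=0$. Otherwise identify $K_j\otimes\Pi^{(i)}$ with the image of $p=\alpha_j\otimes\sigma_i$. Then $d_R=1\otimes\sigma_{i+1}$.

Let $v=pv$ be a cycle. Applying $p$ to $d_Rv=0$ and using (2) gives
$$[i]\,pU_jv=[i+1]v.$$
If $j<N$, put $v'=(\alpha_{j+1}\otimes1)v\in K_{j+1}\otimes\Pi^{(i-1)}$. Then $d_Rv'=pv'$, so
$$[i][j+1]\,d_Rv'=[i][j]\,pU_jv-[i][j-1]v=[i+j]v.$$
Thus $v$ is a boundary. If $j=N$, then $[N]pU_Nv=[n]v$ by (H2). Hence $[N+i]v=0$, and $v=0$. ∎

If $h=\infty$, the only homology is therefore $H_0=S$. In the Dynkin case $\Pi^{(i)}=0$ for $i>h-N$. So $\Pi$ is finite-dimensional, and the only other homology is
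$$H_N=K_N\otimes\Pi^{(h-N)}.\tag{3}$$

## 4. The algebra of a cut

A cut $C$ defines a grading, with the arrows of $C$ in degree $1$ and the others in degree $0$.

The operator $U$ preserves this grading. Indeed, if $U\neq0$ on $e_xV^2e_y$, then Lemma 1 gives a path of length $N-2$ from $y$ to $x$. Hence all paths of length two from $x$ to $y$ have the same degree.

So $\Pi=\bigoplus_r\Pi_r$ is graded, with $\Pi_0=\Lambda_C$. Since $\omega$ has degree $1$, Lemma 1 shows that $K_j=K_j^0\oplus K_j^1$ lies in degrees $0$ and $1$. Also $K_N^0=0=K_0^1$.

**Proposition 3.** Suppose $Q_C$ is acyclic, and that $(Q,U)$ is Dynkin or $h=\infty$. Then $\Lambda=\Lambda_C$ has global dimension at most $n$, and $\widehat\Lambda\cong\Pi$ as graded algebras. It is $n$-RF in the first case and $n$-representation-infinite in the second.

*Proof.* We split a bimodule complex by degree, as Amiot, Iyama and Reiten do for Calabi–Yau algebras [AIR].

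*Step 1: a resolution.* Put $L_j=\Lambda\otimes K_j\otimes\Pi$, with differential $d=d_L+(-1)^jd_R$. Here $d_L$ moves the first factor of $K_j$ into $\Lambda=\Pi/(C)$. We have $H_0(L)=\Lambda\otimes_\Pi\Pi=\Lambda$.

Filter the left factor $\Lambda$ by path length. The filtration is finite, and its quotients are sums of summands of the Koszul complex. By Lemma 2,
$$H_j(L)=0\quad\text{for }1\le j\le n,\text{ and also for }j=N\text{ if }h=\infty.\tag{4}$$
The degree $0$ part $B=\Lambda\otimes K^0_\bullet\otimes\Lambda$ of $L$ is thus a projective bimodule resolution of $\Lambda$, of length at most $n$. So $\operatorname{gl.dim}\Lambda\le n$.

*Step 2: its dual.* Let $B'=\Lambda\otimes K^1_\bullet\otimes\Lambda$, with differential given by the same formula. We have
$$\operatorname{Hom}_{\Lambda^e}(B_j,\Lambda^e)=\Lambda\otimes(K_j^0)^*\otimes\Lambda,$$
and $\iota$ identifies this with $B'_{N-j}$. For $\xi\in(K_{j-1}^0)^*$, the duals of $d_L$ and $d_R$ send $1\otimes\xi\otimes1$ to
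$$\sum_{a\notin C}1\otimes(a^*\xi)\otimes a\qquad\text{and}\qquad\sum_{a\notin C}a\otimes(\xi a^*)\otimes1 .$$
Here $(a^*)$ is the basis dual to the arrows, and juxtaposition is the tensor product of functionals.

Under $\iota$ the second map is $d_L$. By (H3), the first is $(-1)^nd_R$. So the dual of $d:B_j\to B_{j-1}$ is $(-1)^j$ times $d:B'_{N-j+1}\to B'_{N-j}$.

Since $\mathbf R\!\operatorname{Hom}_{\Lambda^e}(\Lambda,\Lambda^e)\cong\mathbf R\!\operatorname{Hom}_\Lambda(D\Lambda,\Lambda)$, we obtain, naturally in the module $M$,
$$H^{-i}(\nu_n^{-1}M)=H_{i+1}(B'\otimes_\Lambda M).$$

*Step 3: the translates.* For $r\ge0$, the degree $r+1$ part $L^{r+1}$ of $L$ fits into an exact sequence of complexes
$$0\to B\otimes_\Lambda\Pi_{r+1}\to L^{r+1}\to B'\otimes_\Lambda\Pi_r\to0 .$$
The left term resolves $\Pi_{r+1}$, and $H_0(L^{r+1})=0$. By (4), the long exact sequence gives
$$H^0(\nu_n^{-1}\Pi_r)\cong\Pi_{r+1},\qquad H^{-i}(\nu_n^{-1}\Pi_r)=0\quad(0<i<n).\tag{5}$$
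The isomorphism is the connecting map, which is multiplication up to sign.

Taking $r=0$ gives $\operatorname{Ext}^n_\Lambda(D\Lambda,\Lambda)\cong\Pi_1$ as bimodules. For general $r$, multiplication $\Pi_1\otimes_\Lambda\Pi_r\to\Pi_{r+1}$ is then bijective. Hence $\widehat\Lambda\cong\Pi$.

If $h=\infty$, then $H^{-n}$ vanishes too. So $\nu_n^{-r}\Lambda=\Pi_r$ for all $r\ge0$, and $\Lambda$ is $n$-representation-infinite.

*Step 4: the Dynkin case.* Suppose $M=\nu_n^{-r}\Lambda e_x$ is isomorphic to $\Pi_re_x$, as it is for $r=0$. By (5), $\nu_n^{-1}M$ has cohomology only in degrees $0$ and $-n$. It splits accordingly, because $\operatorname{Ext}_\Lambda^{n+1}=0$.

It is also indecomposable. So either $\nu_n^{-1}M\cong\Pi_{r+1}e_x$, or $\operatorname{Ext}^i_\Lambda(D\Lambda,M)=0$ for all $i>0$. In the second case $M$ is injective, as its injective dimension is finite. Since $\Pi$ is finite-dimensional, the second case is reached at some $r=r_x$.

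The injectives $\nu_n^{-r_x}\Lambda e_x$ are pairwise nonisomorphic. Otherwise $\Lambda e_y\cong\nu_n^{-r}\Lambda e_x$ for some $x,y$ and $0<r\le r_x$. Then $\nu_n\Lambda e_y=(\nu\Lambda e_y)[-n]$ would be a module, which is impossible.

So all indecomposable injectives lie in $\mathcal U$, and $\Lambda$ is $n$-RF by (F1). ∎

## 5. Gradings and transitivity

The next lemma replaces the analysis of cyclic walks in [IO1, §5].

**Lemma 4.** Let $(Q,U)$ be Dynkin. Give the bimodule $V$ an $\mathbb R$-grading preserved by $U$, and choose the arrows homogeneous. Then all $\omega_x$ have the same degree $w$, and every closed path of length $m$ has degree $mw/N$.

*Proof.* Fix a real number $z>0$. To a graded bimodule $M$ attach the matrix with entries $\sum_g\dim(e_xM_ge_y)z^g$. This takes tensor products to matrix products. Let $E_j$ and $F_i$ be the matrices of $K_j$ and $\Pi^{(i)}$.

By (H1), the operators $R_i=q-U_i$ are invertible and satisfy the braid relations. So $R_1\cdots R_j$ conjugates $U_i$ to $U_{i+1}$ for $i<j$. It therefore gives graded isomorphisms
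$$K_j\otimes V\cong V\otimes K_j,\qquad \operatorname{im}\sigma_j\otimes V\cong V\otimes\operatorname{im}\sigma_j.$$
Thus $E_1$ commutes with all $E_j$ and $F_i$.

The matrix $E_1$ is nonnegative and irreducible. Its Perron–Frobenius eigenspace is spanned by a positive vector $v$, which is therefore a common eigenvector. Write $E_jv=\lambda_jv$ and $F_iv=\mu_iv$.

The matrix $E_N$ is diagonal with entries $z^{\deg\omega_x}$. Taking $z\ne1$ shows that these degrees have a common value $w$. So $\lambda_N=z^w$ for every $z$.

By (3), taking Euler characteristics of the Koszul complex gives
$$\Big(\sum_{j=0}^N(-t)^j\lambda_j\Big)\Big(\sum_i t^i\mu_i\Big)=1+ct^h$$
for a constant $c$. All roots of the first factor thus have the same modulus, which must be $z^{-w/N}$. The sum of their reciprocals is $\lambda_1$. Hence
$$\lambda_1\le Nz^{w/N}.$$

A closed path of length $m$ and degree $g$ contributes $z^g$ to a diagonal entry of $E_1^m$. So
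$$z^g\le\lambda_1^m\le N^mz^{mw/N}\qquad\text{for all }z>0.$$
Letting $z\to0$ and $z\to\infty$ gives $g=mw/N$. ∎

**Proof of Theorem A.** Let $C$ be a cut. By Lemma 4, a closed path of length $m$ passes through $C$ exactly $m/N$ times. So $Q$ is coloured and $Q_C$ is acyclic. Proposition 3 now gives part 2.

Call $f:Q_0\to\mathbb Z$ a *height function* if $f(y)-f(x)\in\{1,-n\}$ for every arrow $x\to y$. The arrows with difference $-n$ form a cut $C_f$.

Every cut arises in this way. Indeed, $\operatorname{length}-N\deg$ vanishes on closed paths, and $Q$ is strongly connected, so its value on paths from $x$ to $y$ has the form $f(y)-f(x)$.

If $Q$ is coloured, the length of a path from a base vertex, reduced modulo $N$ to $\{0,\dots,n\}$, is a height function. This proves part 1.

Let $x$ be a source of $Q_C$, where $C=C_f$. All arrows into $x$ lie in $C$. No arrow out of $x$ does, since each lies on a closed path of length $N$. Hence $f+N\delta_x$ is a height function, and $\Lambda_Ce_x$ is simple and not injective. By (F2) and part 2, the $n$-APR tilt at $x$ is the algebra of the cut defined by $f+N\delta_x$.

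Now let $f,f'$ be height functions. After adding a constant to $f'$, we may assume $f'\ge f$ and $f'\equiv f\pmod N$. Suppose $f\neq f'$. Among the vertices maximising $f'-f$, choose $x$ with $f(x)$ minimal.

If an arrow $y\to x$ were not in $C_f$, then $f(y)=f(x)-1$ and $f'(y)\ge f'(x)-1$. This contradicts the choice of $x$. So $x$ is a source of $Q_{C_f}$, and $f+N\delta_x\le f'$. Induction on $\sum_x(f'(x)-f(x))$ proves part 3. ∎

## 6. The Gabriel criterion

Let $(Q,U)$ be unitary. By (2), $\alpha_m$ and $\sigma_m$ are orthogonal projections. Put $\varphi_x=\|\omega_x\|$. For a bimodule endomorphism $Y$ of $V^m$ put
$$\operatorname{Tr}Y=\sum_{x,y}\varphi_x\varphi_y\operatorname{tr}\big(Y|_{e_xV^me_y}\big).$$

**Lemma 5.** The vector $\varphi$ is a Perron–Frobenius vector of $Q$, and $\rho=[N]$. For every bimodule endomorphism $Y$ of $V$,
$$\operatorname{Tr}\big(U(1\otimes Y)\big)=\operatorname{Tr}\big(U(Y\otimes1)\big)=[n]\operatorname{Tr}Y.$$

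*Proof.* Put $\beta=1\otimes\alpha_N$ on $V^{N+1}$. The mirror forms of (2) and (H2) give
$$\beta(\alpha_N\otimes1)\beta=\frac{[n]^2-[N][n-1]}{[N]^2}\,\beta=\frac{\beta}{[N]^2}.\tag{6}$$

By (H3) we can write $\omega=\sum_aa\,\partial_a=(-1)^n\sum_a\partial_a\,a$. As $a$ runs through the arrows $x\to y$, the vectors $a\omega_y/\varphi_y$ and $\omega_xa/\varphi_x$ form orthonormal bases of $e_x(V\otimes K_N)e_y$ and $e_x(K_N\otimes V)e_y$.

Their matrix of inner products is $\pm(\varphi_x\varphi_y)^{-1}$ times the Gram matrix of the $\partial_a$. By (6) it is $[N]^{-1}$ times a unitary matrix. A positive semidefinite unitary matrix is the identity, so
$$\langle\partial_a,\partial_b\rangle=\delta_{ab}\,\varphi_x\varphi_y/[N].\tag{7}$$
Summing $\|\partial_a\|^2$ over the arrows out of $x$ gives $[N]\varphi_x=\sum_{a:x\to y}\varphi_y$. This proves the first statement.

For $v,v'\in e_yV$, (H2) gives $[N]\langle U_N\omega_yv,\omega_yv'\rangle=[n]\varphi_y^2\langle v,v'\rangle$. By (7), this says
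$$\sum_{a:x\to y}\varphi_x\langle U(av),av'\rangle=[n]\varphi_y\langle v,v'\rangle,$$
where the sum is over all arrows into $y$. Take $v=Yb$ and $v'=b$, multiply by the value of $\varphi$ at the end of $b$, and sum over all arrows $b$. This gives the formula for $1\otimes Y$. The other formula is its mirror image. ∎

**Proof of Theorem B.** If $[2]\ge2$, then $h=\infty$ and $\rho=[N]\ge N$. Otherwise $[2]=2\cos\theta$ with $0<\theta<\pi/2$, and $\rho=\sin N\theta/\sin\theta<N$. By Proposition 3, it remains to show that $(Q,U)$ is Dynkin in the second case. We use Wenzl's positivity argument [We].

Let $m$ be the least positive integer with $[m]\le0$. Then $N<m\le h$. For $1\le i\le m-N$ put $p_i=\alpha_N\otimes\sigma_i$, which is nonzero exactly when $\sigma_i$ is. By (1), (2) and (H2),
$$p_i(1\otimes\sigma_{i+1})p_i=\frac{[N+i]}{[N][i+1]}\,p_i .$$
Starting from $\sigma_1\ne0$, this shows inductively that $\sigma_{m-N}\ne0$.

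Now take $i=m-N$. The left side is positive semidefinite, so $[m]=0$ and $m=h$. It follows that $(1\otimes\sigma_{i+1})p_i=0$. Since $\sigma_{i+1}=\sigma_{i+1}(1\otimes\sigma_i)$, this means
$$\sum_a\partial_a\otimes\sigma_{i+1}(av)=0\qquad\text{for all }v\in V^i.$$
The $\partial_a$ are linearly independent by (7). Hence $\sigma_{h-N+1}=0$. ∎

## 7. Proof of Theorem D

The "only if" part is in (F2). For the converse we may assume that $\Lambda$ is not semisimple. Identify $\widehat{\Lambda'}$ with $\Gamma=\widehat\Lambda$, and let $\deg$ and $\deg'$ be the two preprojective gradings.

We use the following known description of the minimal projective resolution $P_\bullet$ of the simple $\Gamma$-module at $x$, placed in degree $0$.

**(R)** For a preprojective grading, $P_N\cong\Gamma e_x$ is generated in degree $1$. The components of $P_N\to P_n$ generate $e_x\operatorname{rad}\Gamma$ as a right module.

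To see this, take the Auslander–Reiten $(n+2)$-angle
$$\nu_n\Lambda e_x\to X_n\to\dots\to X_1\to\Lambda e_x$$
in $\mathcal U$ [IY, Theorem 3.10]. Its first map is a source map and its last is a sink map. By (F1), $\operatorname{Hom}(\mathcal U,\mathcal U[i])=0$ for $0<|i|<n$. So applying $\bigoplus_i\operatorname{Hom}(\nu_n^i\Lambda,-)$ gives $P_N\to\dots\to P_0$. See also [GI].

*Step 1: making the gradings commute.* Gradings are cocharacters of the algebraic group $\operatorname{Aut}\Gamma$. Let $T_0$ be the torus of conjugations by the elements $\sum_xt_xe_x$. It commutes with $\deg$. Choose a maximal torus $T$ containing both. Maximal tori are conjugate, so we may assume that $T$ contains $\deg'$ as well.

The torus $T$ preserves $\Gamma_0=\Lambda$. Since $HH^1(\Lambda)=0$,
$$\dim\operatorname{Aut}\Lambda\le\dim\operatorname{Der}\Lambda=\dim\Lambda-\dim Z(\Lambda)=\dim\operatorname{Inn}\Lambda.$$
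So the identity component of $\operatorname{Aut}\Lambda$ is $\operatorname{Inn}\Lambda$. The image of $T_0$ is a maximal torus of this group. Hence $T$ and $T_0$ have the same image in $\operatorname{Aut}\Lambda$.

There are therefore integers $m_x$ with $\deg'=m_x-m_y$ on $e_x\Lambda e_y$. The formula
$$\varepsilon=\deg'-\deg-m_x+m_y\quad\text{on }e_x\Gamma e_y$$
defines a grading of $\Gamma$ that commutes with $\deg$ and vanishes on $\Lambda$.

*Step 2: $\varepsilon=0$.* Take $P_\bullet$ to be $(\deg,\varepsilon)$-graded. Giving $e_yP_j$ the degree $\deg+\varepsilon+m_y-m_x$ makes it $\deg'$-graded. By (R) for both gradings, the generator $g\in e_xP_N$ has $\deg g=1$ and $\varepsilon(g)=0$.

The part of $P_N\to\dots\to P_0$ with $\deg=0$ is a minimal projective resolution over $\Lambda$. Since $\varepsilon$ vanishes on $\Lambda$, this part lies in $\varepsilon$-degree $0$.

Write the image of $g$ as $\sum_ib_ig_i$, where the $g_i$ are homogeneous generators of the summands of $P_n$ and the $b_i$ are homogeneous. For $b_i\ne0$ we have
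$$\deg b_i+\deg g_i=1,\qquad \varepsilon(b_i)+\varepsilon(g_i)=0.$$
So either $b_i\in\Lambda$ or $\deg g_i=0$. In both cases $\varepsilon(b_i)=0$.

By (R), these elements, for all $x$, generate $\Gamma$ together with the idempotents. Hence $\varepsilon=0$, that is,
$$\deg'=\deg+m_x-m_y\quad\text{on }e_x\Gamma e_y.\tag{8}$$

*Step 3: convexity.* By (8) and (F2), $\Lambda'\cong\operatorname{End}(T_m)^{\rm op}$. Since $\deg'\ge0$, also $\operatorname{Hom}(T_m,\nu_n^{-i}T_m)=0$ for $i<0$.

Each indecomposable of $\mathcal U$ lies in $\operatorname{add}\nu_n^{-i}T_m$ for a unique $i$, and this index cannot decrease along a nonzero map. So $T_m$ is convex, and (F2) completes the proof. ∎

## 8. Rigidity and the proof of Theorem C

In the unitary case the relation space $K_2$ determines $U$. The proof is a convexity argument of Kempf–Ness type.

**Lemma 6.** Let $(Q,U)$ and $(Q,U')$ be unitary Hecke quivers of rank $N$. Let $g$ be a bimodule automorphism of $V$ with $(g\otimes g)K_2=K_2'$. Then $g$ carries $U$ to $U'$, and so does the unitary part of $g$.

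*Proof.* Write $g=ue^Y$ with $u$ unitary and $Y$ self-adjoint. After conjugating $U'$ by $u$, we may assume $u=1$.

Positivity of $[2],\dots,[N]$ means $[2]>2\cos(\pi/N)$. On this range
$$[N]=\prod_{j=1}^{n}\big([2]-2\cos(j\pi/N)\big)$$
is strictly increasing in $[2]$. By Lemma 5, both structures therefore have the same $[2]$, and the same $\operatorname{Tr}$ up to a scalar.

Put $Z=Y\otimes1+1\otimes Y$, and let $E_t$ be the orthogonal projection onto $e^{tZ}K_2$. Then $E_0=U/[2]$ and $E_1=U'/[2]$. Lemma 5 gives
$$\operatorname{Tr}(E_0Z)=\operatorname{Tr}(E_1Z).$$
On the other hand $\dot E_t=(1-E_t)ZE_t+E_tZ(1-E_t)$. So, with $J_t=(1-E_t)ZE_t$,
$$\frac{d}{dt}\operatorname{Tr}(E_tZ)=2\operatorname{Tr}(J_t^*J_t)\ge0 .$$
Hence $J_0=0$. Since $Z$ is self-adjoint, it commutes with $E_0$. Thus $U'=U$, and $g\otimes g$ commutes with $U$. ∎

**Proof of Theorem C.** *Part 1.* Let $G$ be the algebraic group of bimodule automorphisms of $V$ that preserve $K_2$. By Lemma 6 it is the stabiliser of $U$. So its Lie algebra is closed under adjoints, and is spanned by self-adjoint elements.

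A self-adjoint element is an $\mathbb R$-grading of $V$ preserved by $U$. By Lemma 4 and strong connectedness, it acts on each $e_xVe_y$ by a scalar of the form $c+m_y-m_x$. So elements of the identity component $G^0$ act by scalars of the form $c\,t_y/t_x$.

Let $C=C_f$ and $\Lambda=\Lambda_C$. The group $G^0$ acts on $\Lambda$ by inner automorphisms, because $f$ increases by $1$ along each arrow of $Q_C$, so that $c$ can be absorbed into the $t_x$.

An automorphism of $\Lambda$ fixing all $e_x$ extends to a graded automorphism of $\widehat\Lambda=\Pi$. This extension preserves each $e_x\Pi_re_y$, which has pure path length $f(y)-f(x)+Nr$. So it is induced by an element of $G$.

Every automorphism of $\Lambda$ permutes the $e_x$ up to an inner automorphism, and $G/G^0$ is finite. Hence $\operatorname{Out}\Lambda$ is finite. In characteristic zero its Lie algebra is $HH^1(\Lambda)$, which therefore vanishes.

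By [HI2, Theorem 1.1], some positive power of $\nu$ is a shift composed with the twist by an automorphism of $\Lambda$. A power of this automorphism is inner. So $\Lambda$ is fractionally Calabi–Yau.

*Part 2.* By part 1, §7 applies. Up to an automorphism of $\Pi$, the second preprojective grading has the form (8). The arrows are then homogeneous of nonnegative degree, and each closed path of length $N$ has degree $1$.

Every arrow lies on such a path. So the arrows have degree $0$ or $1$, and those of degree $1$ form a cut $C'$. The degree $0$ part is $\Lambda_{C'}$.

*Part 3.* Isomorphic Hecke quivers have isomorphic algebras $\Pi$. They give the same tilting class by part 2 and Theorem A.

Conversely, if the tilting classes agree, then $\Pi\cong\Pi'$ by (F2). Pass to the associated graded algebras for the radical filtration. This gives a bijection of vertices and a bimodule isomorphism $V\to V'$ carrying $K_2$ to $K_2'$. By Lemma 6, its unitary part carries $U$ to $U'$. ∎
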